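\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathbb W}
\renewcommand{\P}{\mathbb P}
\newcommand{\rd}{\mathrm d}
\newcommand{\sH}{\mathsf H}
\newcommand{\sfb}{\mathsf b}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}

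\title{Gaussian scaling limits and the plateau of the $n$-component\\ $|\varphi|^4$ model at arbitrary coupling in $d\ge 6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the nearest-neighbour $n$-component $|\varphi|^4$ and spin $O(n)$ models are trivial in dimensions $d\ge6$: all scaling limits taken from the disordered side of the transition are Gaussian. This holds for every $n\ge2$, uniformly in the coupling constant. For $n\ge3$, which includes the classical Heisenberg ferromagnet, earlier proofs needed a small parameter. On a torus, we show that every scaling limit is either a Gaussian field or a random constant, and that a non-Gaussian limit forces a plateau in the two-point function. For the long-range interaction $(-\Delta)^{\alpha/2}$, the results hold when $d>8\alpha/3$.

The proofs rest on a differential inequality for the magnetisation, valid on every finite graph with an absolute constant. It does not use the second Griffiths inequality for $n\ge3$. The nearest-neighbour model in dimensions four and five is not covered.
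\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Two predictions describe a ferromagnet with $n$-component spins above its upper critical dimension. In infinite volume, the scaling limits at and above the critical temperature should be Gaussian, a property known as \emph{triviality}. On a torus, non-Gaussian fluctuations should survive, but only in the constant mode of the field, which then produces a \emph{plateau} in the two-point function \cite{BZ}. Both predictions are universal: they should hold for every $n$ and every strength of the coupling.

The rigorous results fall into two groups. The renormalisation group treats all $n$, but requires weak coupling \cite{BBS,ST,MPS}. The most complete result of this kind on the Euclidean lattice is due to Park \cite{Park}, who determined the critical two-point function, the plateau and the torus scaling limits of the weakly coupled $|\varphi|^4$ model in $d\ge4$. Correlation inequalities treat all couplings, but require $n\le2$. Triviality in $d\ge5$ was proved in 1982 by Aizenman \cite{A82} for $n=1$ and by Fr\"ohlich \cite{F82} for $n=1,2$. For $n=1$, it was extended to $d=4$ in \cite{ADC} and to long-range interactions in \cite{Panis}, and a plateau for the Ising model was obtained in \cite{LPS}. The proofs in the second group use that correlations increase with the couplings, which is the second Griffiths inequality. This inequality is not available for $n\ge3$; see \cite{FFS,Abd} and the discussion in \cite[Section~1.1]{Park}. We know of no earlier proof of triviality for $n\ge3$ that does not use a small parameter.

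In this paper we remove the restrictions on $n$ and on the coupling at the same time. The price is one dimension: for the nearest-neighbour model we need $d\ge6$ instead of $d\ge5$.

\subsection{Definition of the model}

Let $n\ge2$ and $\alpha\in(0,2]$. For even $L\ge4$, let $\Lambda_L=(\Z/L\Z)^d$, and let $\Delta$ be its discrete Laplacian. The case $\alpha=2$ below is the nearest-neighbour model. In the notation of \cite{Park}, $\alpha=2-\eta$.

\begin{definition}\label{def:model}
A measure $\rho$ on $\R^n$ is \emph{admissible} if either
\begin{equation}\label{eq:quartic}
\rho(\rd\varphi)=e^{-\frac14g|\varphi|^4-\frac12\nu|\varphi|^2}\,\rd\varphi\qquad\text{for some } g>0,\ \nu\in\R,
\end{equation}
or $\rho$ is the uniform measure on the sphere of radius $\sqrt\beta$ for some $\beta>0$. For admissible $\rho$, define the probability measure
\begin{equation}
\P_{\rho,L}(\rd\varphi)\propto e^{-\frac12(\varphi,(-\Delta)^{\alpha/2}\varphi)}\prod_{x\in\Lambda_L}\rho(\rd\varphi_x),\qquad \varphi\in(\R^n)^{\Lambda_L},
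\end{equation}
and write $\av{\cdot}_{\rho,L}$ for its expectation.
\end{definition}

The first choice gives the $|\varphi|^4$ model. The second gives the spin $O(n)$ model at inverse temperature $\beta$, which for $n=3$ is the classical Heisenberg model. The two-point function and the susceptibility are
\begin{equation}
G(x,y)=\av{\varphi^{(1)}_x\varphi^{(1)}_y}_{\rho,L},\qquad \chi=\chi_{\rho,L}=\sum_{x\in\Lambda_L}G(0,x).
\end{equation}
Our condition on the dimension is
\begin{equation}\label{eq:dim}
\omega:=\frac{3d}{8}-\alpha>0 .
\end{equation}
For the nearest-neighbour model this means $d\ge6$. It also holds for $d=5$ and $\alpha<15/8$, for $d=4$ and $\alpha<3/2$, and for $d=3$ and $\alpha<9/8$.

\subsection{Limiting scales and states}

\begin{definition}\label{def:state}
A \emph{disordered state} is a probability measure $\mu$ on $(\R^n)^{\Z^d}$, other than the point mass at $0$, which is a local weak limit of measures $\P_{\rho_k,L_k}$ with $\rho_k$ admissible, $L_k\to\infty$ and $\chi_{\rho_k,L_k}\le|\Lambda_{L_k}|^{2/3}$.
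\end{definition}

This includes all limits of torus measures with bounded susceptibility. By a diagonal argument it includes the weak limits of such states, and hence the critical states obtained by approaching the transition from the high-temperature side. It also includes the limits from the predicted critical window, where $\chi$ is of order $|\Lambda_L|^{1/2}$.

We normalise the field by its own variance, so no information on critical exponents is needed. For an integer $R\ge1$, let $B_R=\{0,\dots,R-1\}^d$. For $f:\R^d\to\R^n$ with compact support, let
\begin{equation}
T_R(f)=\frac1{\Sigma_R}\sum_{x\in\Z^d}f(x/R)\cdot\varphi_x,\qquad \Sigma_R^2=\sum_{x,y\in B_R}\mu(\varphi_x^{(1)}\varphi_y^{(1)}).
\end{equation}
On the torus, for $f:\T^d\to\R^n$ with $\T^d=(\R/\Z)^d$, let
\begin{equation}
f_L(x)=\frac{f(x/L)}{|\Lambda_L|},\qquad \Phi_L=\frac1{|\Lambda_L|}\sum_{x\in\Lambda_L}\varphi_x,\qquad \sfb^2=\av{(\Phi_L^{(1)})^2}_{\rho,L}=\frac{\chi}{|\Lambda_L|}.
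\end{equation}

\subsection{Gaussian limits in infinite volume}

The following is our main result.

\begin{theorem}\label{thm:trivial}
Assume \eqref{eq:dim}, and let $f:\R^d\to\R^n$ be bounded with compact support. There exist $C,R_0<\infty$, depending only on $d$, $\alpha$, $\sup|f|$ and the support of $f$, such that for every disordered state $\mu$ and every $R\ge R_0$,
\begin{equation}
\mu\big(T_R(f)^2\big)\le C,\qquad \Big|\log\mu\big(e^{T_R(f)}\big)-\tfrac12\,\mu\big(T_R(f)^2\big)\Big|\le CR^{-\omega/2}.
\end{equation}
In particular, every limit in law of the fields $T_R$ as $R\to\infty$ is Gaussian, even if $\mu$ depends on $R$.
\end{theorem}

\begin{remark}
\textbf{(i)} The constants do not depend on $n$, $g$, $\nu$ or $\beta$. As in \cite{A82,F82}, this means that no tuning of the bare parameters produces an interacting continuum field from disordered states. The theorem is new for $n\ge3$.

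\smallskip\noindent\textbf{(ii)} Also as in \cite{A82,F82}, the theorem does not identify the covariance of the limit.
\end{remark}

\subsection{Torus scaling limits and the plateau}

The next theorem holds at all temperatures.

\begin{theorem}\label{thm:torus}
Assume \eqref{eq:dim}. Let $L\to\infty$, and let the admissible measure $\rho=\rho_L$ depend on $L$ in an arbitrary way. Suppose that $(f_L,\varphi)/\sfb$ converges in law to $\Xi(f)$, jointly for all continuous $f:\T^d\to\R^n$.
\begin{enumerate}
\item[(i)] If $\chi/|\Lambda_L|^{3/8}\to0$, then $\Xi$ is a centred Gaussian field.
\item[(ii)] If $\chi/L^\alpha\to\infty$, then $\Xi(f)=Y\cdot\int_{\T^d}f$ for an $\R^n$-valued random variable $Y$.
\end{enumerate}
Consequently, $\Xi$ is always either a Gaussian field or a random constant.
\end{theorem}

Part (ii) is a standard consequence of the infrared bound. The content of the theorem is part (i), together with the fact that the two regimes overlap. To state the plateau, define the Binder cumulant and the block two-point function by
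\begin{equation}
U=1-\frac{\av{(\Phi_L^{(1)})^4}_{\rho,L}}{3\,\sfb^4},\qquad G_r(x)=\frac1{r^{2d}}\sum_{y,z\in B_r}G(y,x+z)\quad(1\le r\le L).
\end{equation}

\begin{corollary}\label{cor:plateau}
Assume \eqref{eq:dim} and let $u>0$. There exist $c,C,L_0>0$, depending only on $d$, $\alpha$ and $u$, such that if $L\ge L_0$ and $U\ge u$, then $\chi\ge c|\Lambda_L|^{3/8}$ and
\begin{equation}
\max_{x\in\Lambda_L}\Big|\frac{G_r(x)}{\sfb^2}-1\Big|\le CL^{-\omega}\Big(\frac Lr\Big)^{d-\alpha}.
\end{equation}
\end{corollary}

Thus, as soon as the average spin is non-Gaussian, the two-point function is asymptotically constant after averaging over blocks much smaller than the torus. The height $\sfb^2$ of this plateau exceeds the free-field value $L^{-(d-\alpha)}$ by a factor at least $cL^\omega$. For the spin $O(n)$ model, $U$ is continuous in $\beta$ and tends to $\frac{2}{(n+2)|\Lambda_L|}$ as $\beta\to0$ and to $\frac2{n+2}$ as $\beta\to\infty$. The corollary therefore covers the whole crossover from the Gaussian regime to the ordered one.

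\subsection{Magnetisation inequality}

The results above come from an inequality that needs no lattice structure. Let $\Lambda$ be a finite set, let $J_{xy}=J_{yx}\ge0$ with $J_{xx}=0$, and let $\rho$ be admissible. For $h\in[0,\infty)^\Lambda$, let $\av{\cdot}_h$ be the expectation for the probability measure proportional to
\begin{equation}\label{eq:ferro}
\exp\Big(\frac12\sum_{x,y}J_{xy}\,\varphi_x\cdot\varphi_y+\sum_xh_x\varphi_x^{(1)}\Big)\prod_x\rho(\rd\varphi_x).
\end{equation}
The measure $\P_{\rho,L}$ has this form with $h=0$ and $\sum_yJ_{xy}\le4d$; see Appendix~\ref{sec:fourier}. Define the magnetisation, the mean local field and the two-point function by
\begin{equation}
m_x=\av{\varphi_x^{(1)}}_h,\qquad \sH_x=h_x+\sum_yJ_{xy}m_y,\qquad G(x,y)=\av{\varphi_x^{(1)}\varphi_y^{(1)}}_0 .
\end{equation}

\begin{theorem}\label{thm:ineq}
For every $n\ge2$, every ferromagnet \eqref{eq:ferro} and every $h\ge0$,
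\begin{equation}\label{eq:ineq}
0\le(h,m)-\Var_h\big((h,\varphi^{(1)})\big)\le82\sum_{x\in\Lambda}(m_x\sH_x)^{8/5}.
\end{equation}
\end{theorem}

The middle expression vanishes for a Gaussian field, and it measures how far the response to $h$ is from linear. Inequalities of this type, with the mean-field exponent $2$ in place of $8/5$, are classical for $n\le2$; see \cite{AG,ABF,FFS}. Theorem~\ref{thm:ineq} gives the following substitute for the tree diagram bound of \cite{A82,F82}. Let
\begin{equation}
\varepsilon(h)=\big\|(Gh)\,(h+JGh)\big\|_{8/5},
\end{equation}
where the two functions are multiplied pointwise.

\begin{theorem}\label{thm:cumulant}
Let $f:\Lambda\to\R^n$ satisfy $|f_x|\le h_x$ for all $x$. For $k\ge3$, the $k$-th cumulant $\kappa_k$ of $(f,\varphi)$ under $\av{\cdot}_0$ satisfies
\begin{equation}\label{eq:cumulant}
|\kappa_k|\le11\,(k-1)!\,\big(16\sqrt{\varepsilon(h)}\big)^{k-2}\,(h,Gh).
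\end{equation}
If $\varepsilon(h)\le2^{-9}$, then
\begin{equation}\label{eq:mgf}
\Big|\log\av{e^{(f,\varphi)}}_0-\tfrac12\av{(f,\varphi)^2}_0\Big|\le2^{11}\varepsilon(h)\,(h,Gh).
\end{equation}
\end{theorem}

We also obtain a bound on the critical isotherm in every dimension. In terms of the exponent defined by $m\approx h^{1/\delta}$, it says that $\delta\ge11/5$.

\begin{corollary}\label{cor:isotherm}
For each $d\ge1$ there exist $c,h_0>0$ with the following property. Let $m(h)$ be the magnetisation of $\P_{\rho,L}$ in a constant field $h\in(0,h_0]$. If $\chi\ge2$, then $m(h)\ge c\min\{\chi h,h^{5/11}\}$.
\end{corollary}

\begin{proof}
Let $y=h/m(h)$, so that $y(0+)=1/\chi$ and $y'=(m-hm')/m^2$. Theorem~\ref{thm:ineq} gives
\[
0\le y'\le82\,h^{1/5}y^{-6/5}(y+4d)^{8/5}.
\]
Integrating while $y\le1$, we get $\min\{y,1\}^{11/5}\le\chi^{-11/5}+Ch^{6/5}$. The right-hand side is less than $1$ if $h_0$ is small, and then $y\le\chi^{-1}+Ch^{6/11}$.
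\end{proof}

\subsection{Open problems and future directions}

\noindent\textbf{(1) The remaining dimensions:}
If \eqref{eq:ineq} held with an exponent $p\le2$ in place of $8/5$, our proofs would work whenever $p(d-\alpha)>d$. Any $p>5/3$ would settle the nearest-neighbour model in $d=5$. We have not been able to reach this value, although we expect more.

\begin{conjecture}
For every $n$, \eqref{eq:ineq} holds with exponent $2$ and a suitable constant.
\end{conjecture}

\noindent The marginal case $d=4$ would need a further logarithmic gain, as in \cite{ADC}.

\medskip\noindent\textbf{(2) The constant mode:}
At weak coupling, Park \cite{Park} proves that at the critical point $Y$ is a multiple of a random variable with density proportional to $e^{-|y|^4/4}$, and that $\chi$ is of order $|\Lambda_L|^{1/2}$ above the upper critical dimension. At arbitrary coupling we do not identify the law of $Y$. Nor do we show that the infinite-volume critical point lies inside the window where $U$ is bounded below.

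\subsection{Outline of the method}

Write $\zeta=\varphi^{(1)}+i\varphi^{(2)}$. Given $|\zeta|$ and the other $n-2$ components, the arguments of $\zeta$ form an XY model with random couplings. This conditioning is a classical device; see \cite{Dunlop76,KPV,CC}. The conditioned model satisfies Ginibre's inequalities \cite{Ginibre}, and hence a tree diagram bound. However, that bound is a product of conditional expectations, and we have no good control on the average of such a product.

The main idea is to replace the product by a \emph{single} conditional expectation of a polynomial in $\zeta$. In Section~\ref{sec:walk} we use the random walk expansion of \cite{BFS} and differentiate along the walk, in the spirit of \cite{AG}. Of the four legs of the resulting tree diagram, three can be kept inside one expectation. The fourth is a separate conditional magnetisation. When it is below a threshold, we bound it by the threshold. When it is above, we move it inside the expectation at a polynomial cost, using an inequality proved in Section~\ref{sec:rotator}. Optimising the threshold produces the exponent $8/5$.

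In Section~\ref{sec:average} we average over the conditioning. The averages of polynomials in $\zeta$ are bounded by means of a Lee--Yang property, which also turns Theorem~\ref{thm:ineq} into Theorem~\ref{thm:cumulant}. The use of Lee--Yang zeros to pass from the magnetisation to Gaussian limits goes back to Newman \cite{N75,N79}. Section~\ref{sec:limits} combines Theorem~\ref{thm:cumulant} with the infrared bound. The Lee--Yang property is proved in Section~\ref{sec:zeros}, which is independent of the other sections.

\subsection{Notation}

We write $(\cdot,\cdot)$ and $\|\cdot\|_p$ for the $\ell^2(\Lambda)$ pairing and the $\ell^p(\Lambda)$ norm, and $\delta_x$ for the indicator of $x$. The dot product is bilinear on $\C^n$, the first unit vector is $e_1$, and we split $z\in\C^n$ as $(z_1,z_\perp)$. The notation $h>0$ means that $h_x>0$ for all $x$. Expanding the exponential in \eqref{eq:ferro} shows that every monomial in the components of $\varphi$ has nonnegative expectation. This is the first Griffiths inequality. In particular $G(x,y)\ge0$, and $m>0$ when $h>0$.

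\section{The conditioned rotator model}\label{sec:rotator}

In Sections~\ref{sec:rotator} and \ref{sec:walk} we fix $\Lambda$, $J$ and $h\ge0$.

\subsection{Conditioning}

For $\ell\in[0,\infty)^\Lambda$ and $\theta\in(\R/2\pi\Z)^\Lambda$, let
\begin{equation}
\zeta_x=u_x+iv_x=\sqrt{\ell_x}\,e^{i\theta_x},\qquad H_x=h_x+\sum_yJ_{xy}\zeta_y,
\end{equation}
and write $\zeta(h)=\sum_xh_x\zeta_x$ and $u(h)=\sum_xh_xu_x$. Define
\begin{equation}
\mathcal E=\frac12\sum_{x,y}J_{xy}\zeta_x\bar\zeta_y+u(h),\qquad [F]^\ell=\int Fe^{\mathcal E}\prod_x\frac{\rd\theta_x}{2\pi},\qquad \av F^\ell=\frac{[F]^\ell}{[1]^\ell}.
\end{equation}
Since $\rho$ is rotation invariant, $\av{\cdot}^\ell$ is the conditional law of $\zeta=\varphi^{(1)}+i\varphi^{(2)}$ under $\av{\cdot}_h$, given $|\zeta|^2=\ell$ and given $\varphi^{(3)},\dots,\varphi^{(n)}$.

For $a\in\Z^\Lambda$, let $c(a)=\av{e^{i(a,\theta)}}^\ell=\av{\cos(a,\theta)}^\ell$. We abbreviate
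\[
c_x=c(\delta_x),\qquad c_{xy}=c(\delta_x+\delta_y),\qquad c_{xxy}=c(2\delta_x+\delta_y).
\]
A \emph{positive polynomial} is a polynomial with nonnegative coefficients in the variables $\zeta_x$, not involving the $\bar\zeta_x$.

\subsection{Correlation inequalities}

The next lemma collects known facts. Part (i) is Ginibre's inequality \cite{Ginibre}, and part (ii) is due to \cite{Monroe,KPV,Dunlop76}. Part (iii) is related to an inequality of Dunlop and Newman \cite{DN}, and is the rotator analogue of an inequality of Regev and Stephens-Davidowitz \cite{RSD}. We include the proofs of (ii) and (iii).

\begin{lemma}\label{lem:classical}
For all $a,b\in\Z^\Lambda$ and $x,y,z\in\Lambda$, the following hold.
\begin{enumerate}
\item[(i)] $c(a)\ge0$ and $\Cov^\ell(\cos(a,\theta),\cos(b,\theta))\ge0$. Hence $\av F^\ell$ is nonnegative and nondecreasing in $\ell$ for every positive polynomial $F$.
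\item[(ii)] $\Cov^\ell(v_xv_y,u_z)\le0$.
\item[(iii)] $c(a)^2c(b)^2\le c(a+b)\,c(a-b)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of (ii) and (iii)]
Take two independent copies $\theta,\theta'$ and substitute $\theta=\phi+\psi$, $\theta'=\phi-\psi$. This substitution preserves normalised Haar measure.

For (ii), let $A=u+u'$, $B=u'-u$, $C=v+v'$ and $D=v-v'$. At each site,
\[
(A,B,C,D)=2\sqrt\ell\,(\cos\phi\cos\psi,\ \sin\phi\sin\psi,\ \sin\phi\cos\psi,\ \cos\phi\sin\psi),
\]
so every monomial in these variables has nonnegative Haar integral. Moreover,
\[
\mathcal E+\mathcal E'=\frac14\sum_{x,y}J_{xy}(A_xA_y+B_xB_y+C_xC_y+D_xD_y)+\sum_xh_xA_x
\]
has nonnegative coefficients. Therefore $(v_xv_y-v_x'v_y')(u_z'-u_z)=\frac12(C_xD_y+D_xC_y)B_z$ has nonnegative expectation. This expectation is $-2\Cov^\ell(v_xv_y,u_z)$.

For (iii), write $\mathcal E=\sum_qK_q\cos(q,\theta)$, a finite sum over $q\in\Z^\Lambda$ with $K_q\ge0$. Then
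\[
e^{\mathcal E+\mathcal E'}=\exp\Big(2\sum_qK_q\cos(q,\phi)\cos(q,\psi)\Big)
\]
is a positive semidefinite kernel in $(\phi,\psi)$, and it is even in each variable. Let $Q(a,b)$ be the expectation of $\cos(a,\phi)\cos(b,\psi)$ in the two-copy measure. Then $c(a)c(b)=Q(a+b,a-b)$, and in particular $c(a)=Q(a,a)$. The claim is now the Cauchy--Schwarz inequality for $Q$.
\end{proof}

The following consequence allows us to move a magnetisation inside an expectation.

\begin{lemma}\label{lem:absorb}
For every $x\in\Lambda$,
\begin{equation}
\sqrt{\ell_x}\;c_x^5\,\av{\zeta_xH_x}^\ell\le2\av{\zeta_x^2H_x}^\ell .
\end{equation}
\end{lemma}

\begin{proof}
Expanding $H_x$, it is enough to show that $c_x^6\le2c_{xx}$ and that $c_x^5c_{xy}\le2c_{xxy}$ for $y\ne x$. The first holds because $c_x^4\le c_{xx}$ by Lemma~\ref{lem:classical}(iii). For the second, the same lemma gives
\begin{equation}\label{eq:twoCS}
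c_x^2c_{xy}^2\le c_{xxy}\,c_y,\qquad c_x^2c_y^2\le c_{xy}\,c(\delta_x-\delta_y).
\end{equation}
If $c_y=0$, then $c_xc_{xy}=0$ and there is nothing to prove, so assume $c_y>0$. Since $c_{xy}\ge0$, we have $c(\delta_x-\delta_y)\le2\av{\cos\theta_x\cos\theta_y}^\ell$. By Lemma~\ref{lem:classical}(i),
\[
c_x\,c(\delta_x-\delta_y)\le2\av{\cos^2\theta_x\cos\theta_y}^\ell=2c_y-2\av{\sin^2\theta_x\cos\theta_y}^\ell\le2c_y,
\]
where the last step is the first Griffiths inequality. The second inequality in \eqref{eq:twoCS} now gives $c_x^3c_y\le2c_{xy}$. Multiplying by $c_x^2c_{xy}$ and using the first inequality in \eqref{eq:twoCS}, we obtain $c_x^5c_{xy}c_y\le2c_{xxy}c_y$.
\end{proof}

\section{Random walk expansion}\label{sec:walk}

Let
\begin{equation}
\Psi(\ell)=\av{u(h)}^\ell=\av{\zeta(h)}^\ell,\qquad \mathcal N(\ell)=\Psi(\ell)-\Var^\ell(u(h)).
\end{equation}
The aim of this section is the next proposition. Its right-hand side is linear in $\av{\cdot}^\ell$, so it can be averaged over $\ell$.

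\begin{proposition}\label{prop:quenched}
For all $\ell\in[0,\infty)^\Lambda$ and all $\sigma,\tau\in(0,\infty)^\Lambda$,
\begin{equation}\label{eq:quenched}
\mathcal N(\ell)\le\sum_x\av{\zeta_xF_x}^\ell,\qquad\text{where}\quad F_x=\tau_x\sigma_x\,\zeta_xH_x+\frac{\tau_x}{2\sigma_x}\,H_x^2+\frac2{\tau_x^4}\,\zeta_xH_x^2 .
\end{equation}
\end{proposition}

\subsection{The expansion}

A walk $\gamma$ from $x$ to $y$ consists of sites $x=x_0,\dots,x_k=y$, with $k\ge0$, and holding times $s_0,\dots,s_k>0$. Its local time is $t_\gamma=\sum_is_i\delta_{x_i}$. Define measures on walks by
\begin{equation}
\W_{xy}(\rd\gamma)=\prod_{i=1}^k\frac{J_{x_{i-1}x_i}}2\prod_{i=0}^k\rd s_i,\qquad \W_x=\sum_y\frac{h_y}2\,\W_{xy}.
\end{equation}
We set $[F]^\ell=0$ if $\ell$ has a negative entry. The following is a form of the expansion of Brydges, Fr\"ohlich and Spencer \cite{BFS}.

\begin{lemma}\label{lem:walk}
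For every positive polynomial $F$ and every $x\in\Lambda$,
\begin{equation}\label{eq:walk}
[\zeta_xF]^\ell=\frac12\int_0^{\ell_x}[H_xF]^{\ell-s\delta_x}\,\rd s=\int\W_x(\rd\gamma)\,[F]^{\ell-t_\gamma}.
\end{equation}
Moreover,
\begin{equation}\label{eq:twobounds}
\av{\zeta_xF}^\ell\le\frac{\ell_x}2\av{H_xF}^\ell,\qquad \av{\zeta_xF}^\ell\le\av{\zeta_x}^\ell\av F^\ell .
\end{equation}
\end{lemma}

\begin{proof}
Let $M_s$ denote the average over the circle $|\zeta|^2=s$. The identity
\[
M_\ell(\zeta P)=\int_0^\ell M_s(\partial P/\partial\bar\zeta)\,\rd s
\]
holds for every monomial $P=\zeta^a\bar\zeta^b$, and hence for every entire function of $(\zeta,\bar\zeta)$. Apply it in the variable $\zeta_x$ to $P=Fe^{\mathcal E}$. Since $\partial\mathcal E/\partial\bar\zeta_x=H_x/2$, this gives the first equality in \eqref{eq:walk}. The second follows by iteration. The remainder after $k$ steps is $O(C^k/k!)$, because the holding times sum to at most $\sum_x\ell_x$.

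For a positive polynomial $F$, the function $[F]^\ell$ is an entire power series in $\ell$ with nonnegative coefficients. It is thus nondecreasing, and the first equality in \eqref{eq:walk} gives the first bound in \eqref{eq:twobounds}. For the second bound, use $[F]^{\ell-t_\gamma}\le[1]^{\ell-t_\gamma}\av F^\ell$, which follows from Lemma~\ref{lem:classical}(i), and then \eqref{eq:walk} with $F=1$.
\end{proof}

\subsection{Derivative in the local time}

The proof above also shows that $\Psi$ is smooth on $[0,\infty)^\Lambda$. We write $\partial_x=\partial/\partial\ell_x$.

\begin{lemma}\label{lem:derivative}
We have $\mathcal N(\ell)=\Psi(\ell)^2-\av{\zeta(h)^2}^\ell$, and $\ell_x\,\partial_x\Psi(\ell)\le\av{\zeta_xH_x}^\ell$ for every $x$.
\end{lemma}

\begin{proof}
Let $F$ be a positive polynomial which is homogeneous of degree $k$. The integral $[F]^\ell$ does not change if all angles are shifted by the same amount. Differentiating in the shift gives the Ward identity $\av{F\bar\zeta(h)}^\ell=2k\av F^\ell+\av{F\zeta(h)}^\ell$. Since $u=(\zeta+\bar\zeta)/2$,
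\begin{equation}\label{eq:ward}
\Cov^\ell(\Re F,u(h))=k\av F^\ell+\av{F\zeta(h)}^\ell-\av F^\ell\,\Psi(\ell)\le k\av F^\ell,
\end{equation}
where we used \eqref{eq:twobounds}. The equality in \eqref{eq:ward} with $F=\zeta(h)$ is the first claim.

For the second claim, note that
\[
2\ell_x\partial_x\mathcal E=h_xu_x+\sum_yJ_{xy}(u_xu_y+v_xv_y)=\Re(\zeta_xH_x)+2\sum_yJ_{xy}v_xv_y .
\]
The last sum is negatively correlated with $u(h)$, by Lemma~\ref{lem:classical}(ii). Therefore
\[
2\ell_x\partial_x\Psi=h_x\av{u_x}^\ell+\Cov^\ell\big(2\ell_x\partial_x\mathcal E,u(h)\big)\le h_x\av{\zeta_x}^\ell+\Cov^\ell\big(\Re(\zeta_xH_x),u(h)\big).
\]
Apply \eqref{eq:ward} to $h_x\zeta_x$ with $k=1$, and to $\sum_yJ_{xy}\zeta_x\zeta_y$ with $k=2$. This bounds the right-hand side by $2\av{\zeta_xH_x}^\ell$.
\end{proof}

\begin{lemma}\label{lem:local}
With $F_x$ as in \eqref{eq:quenched}, we have $2\av{\zeta_x}^\ell\,\partial_x\Psi(\ell)\le\av{F_x}^\ell$ for all $\ell$.
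\end{lemma}

\begin{proof}
We may assume $\ell_x>0$. Let $X=\av{\zeta_xH_x}^\ell/\sqrt{\ell_x}$. By Lemma~\ref{lem:derivative}, and since $c_x\le\tau_x+\tau_x^{-4}c_x^5$,
\[
\av{\zeta_x}^\ell\,\partial_x\Psi(\ell)\le c_xX\le\tau_xX+\tau_x^{-4}c_x^5X .
\]
We now use the first bound in \eqref{eq:twobounds} twice. Together with $2/\sqrt{\ell_x}\le\sigma_x+1/(\sigma_x\ell_x)$, it gives
\[
2X\le\sigma_x\av{\zeta_xH_x}^\ell+\frac1{2\sigma_x}\av{H_x^2}^\ell .
\]
Together with Lemma~\ref{lem:absorb}, it gives $c_x^5X\le2\av{\zeta_x^2H_x}^\ell/\ell_x\le\av{\zeta_xH_x^2}^\ell$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quenched}]
By Lemma~\ref{lem:derivative}, and by \eqref{eq:walk} with $F=1$ and with $F=\zeta(h)$,
\[
[1]^\ell\,\mathcal N(\ell)=\sum_{y,z}\frac{h_yh_z}2\int_{t_\gamma\le\ell}\W_{yz}(\rd\gamma)\,[1]^{\ell-t_\gamma}\big(\Psi(\ell)-\Psi(\ell-t_\gamma)\big).
\]
Let $T$ be the total time of $\gamma$, let $\gamma(s)$ be its position at time $s$, and let $t(s)$ be its local time up to time $s$. Then
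\[
\Psi(\ell)-\Psi(\ell-t_\gamma)=\int_0^T\partial_{\gamma(s)}\Psi(\ell-t(s))\,\rd s .
\]
Cutting $\gamma$ at time $s$ splits one holding time into two. It maps the measure $\W_{yz}(\rd\gamma)\,\rd s$ to $\sum_x\W_{yx}(\rd\gamma')\W_{xz}(\rd\gamma'')$. Time reversal maps $\W_{yx}$ to $\W_{xy}$ and preserves local times. Summing over $y$ and $z$, we obtain
\begin{align*}
[1]^\ell\,\mathcal N(\ell)&=2\sum_x\int_{t_{\gamma'}\le\ell}\W_x(\rd\gamma')\,\partial_x\Psi(\ell-t_{\gamma'})\int\W_x(\rd\gamma'')\,[1]^{\ell-t_{\gamma'}-t_{\gamma''}}\\
&=2\sum_x\int_{t_{\gamma'}\le\ell}\W_x(\rd\gamma')\,\partial_x\Psi(\ell-t_{\gamma'})\,[\zeta_x]^{\ell-t_{\gamma'}}\\
&\le\sum_x\int\W_x(\rd\gamma')\,[F_x]^{\ell-t_{\gamma'}}=\sum_x[\zeta_xF_x]^\ell .
\end{align*}
The inequality is Lemma~\ref{lem:local} at $\ell-t_{\gamma'}$, and the equalities before and after it are \eqref{eq:walk}.
\end{proof}

\section{Magnetisation and cumulants}\label{sec:average}

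\subsection{Zero-free region}

Define
\begin{equation}
\Omega=\{z\in\C^n:\Re z_1>|\Im z_\perp|\},\qquad \mathcal C=\{(y_1,iy_\perp):y\in\R^n,\ y_1\ge|y_\perp|\},
\end{equation}
and $Z(z)=\av{\exp\sum_xz_x\cdot\varphi_x}_0$ for $z\in(\C^n)^\Lambda$. The function $Z$ is even and entire, of order at most $4/3$. The next proposition is proved in Section~\ref{sec:zeros}.

\begin{proposition}\label{prop:LY}
The function $Z$ has no zeros in $\Omega^\Lambda$. For $z\in\Omega^\Lambda$ and $a\in\mathcal C^\Lambda$, the derivative in the direction $a$ satisfies $\Re\partial_a\log Z(z)\ge0$.
\end{proposition}

\begin{lemma}\label{lem:LYcons}
Let $h>0$.
\begin{enumerate}
\item[(i)] There are $0<s_1\le s_2\le\cdots$ with $Z(she_1)=\prod_j(1+s^2/s_j^2)$ and $\sum_j2s_j^{-2}=(h,Gh)$.
\item[(ii)] $m_x\le(Gh)_x$ for all $x$.
\item[(iii)] $\av{\zeta_x^{\,p}H_x^{\,q}}_h\le e^2\,p!\,q!\,m_x^p\,\sH_x^q$ for all $x$ and all integers $p,q\ge0$.
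\end{enumerate}
\end{lemma}

\begin{proof}
(i) As a function of $s^2$, $Z(she_1)$ is entire of order at most $2/3$, and its zeros are negative. Apply Hadamard's theorem and compare the coefficients of $s^2$.

(ii) The function $\mathsf m(s)=\av{\varphi_x^{(1)}}_{sh}$ is holomorphic with nonnegative real part on $\{\Re s>0\}$. The Schwarz--Pick lemma gives $\mathsf m'(s)\le\mathsf m(s)/s$ for $s>0$. Hence $\mathsf m(s)/s$ is nonincreasing, and $\mathsf m(1)\le\mathsf m'(0)=(Gh)_x$.

(iii) Let $a\in[0,\infty)^\Lambda$ and $P(w)=\av{e^{w\zeta(a)}}_h$. Then $P(w)$ is a positive multiple of
\[
\Big\langle\exp\sum_x(A_x\zeta_x+B_x\bar\zeta_x)\Big\rangle_0,\qquad A=\tfrac12h+wa,\quad B=\tfrac12h .
\]
This is the value of $Z$ at $z=(A+B,\,i(A-B),0,\dots,0)$, and $z_x\in\Omega$ exactly when $\Re A_x>0$ and $\Re B_x>0$. By rotation invariance we may replace $(A,B)$ by $(e^{-i\vartheta}A,e^{i\vartheta}B)$. For $w\notin(-\infty,0]$, the choice $\vartheta=\frac12\arg w$ shows that $P(w)\ne0$. Since $P(0)=1$ and $P$ has order less than $2$, Hadamard's theorem gives
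\[
P(w)=e^{P'(0)w}\prod_j(1+w/w_j)e^{-w/w_j},\qquad w_j>0 .
\]
Thus $\av{e^{\zeta(a)}}_h\le e^{(a,m)}$, and in particular $\av{\exp(\zeta_x/m_x+H_x/\sH_x)}_h\le e^2$. Every term in the expansion of this exponential has nonnegative expectation, by Lemma~\ref{lem:classical}(i). The claim follows by keeping one term.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ineq}}

By continuity we may assume $h>0$. Let $W(s)=\log Z(she_1)$. At the field $sh$, the middle expression in \eqref{eq:ineq} equals
\begin{equation}\label{eq:count}
sW'(s)-s^2W''(s)=\sum_j\frac{4s^4}{(s^2+s_j^2)^2},
\end{equation}
by Lemma~\ref{lem:LYcons}(i). This proves the lower bound.

For the upper bound, recall that a variance is at least the mean of the conditional variance. By Proposition~\ref{prop:quenched} and Lemma~\ref{lem:LYcons}(iii), for deterministic $\sigma$ and $\tau$,
\begin{align*}
(h,m)-\Var_h(u(h))&\le\av{\mathcal N(|\zeta|^2)}_h\le\sum_x\av{\zeta_xF_x}_h\\
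&\le e^2\sum_x\Big(2\tau_x\sigma_x\,m_x^2\sH_x+\frac{\tau_x}{\sigma_x}\,m_x\sH_x^2+\frac8{\tau_x^4}\,m_x^2\sH_x^2\Big).
\end{align*}
Choose $\sigma_x=(\sH_x/m_x)^{1/2}$ and $\tau_x=(m_x\sH_x)^{1/10}$. The right-hand side becomes $11e^2\sum_x(m_x\sH_x)^{8/5}$, and $11e^2<82$. \qed

\subsection{Proof of Theorem~\ref{thm:cumulant}}

Again we may assume $h>0$. The sum \eqref{eq:count} is at least $1$ at $s=s_1$. Theorem~\ref{thm:ineq} and Lemma~\ref{lem:LYcons}(ii), applied at the field $s_1h$, therefore give $1\le82\,(s_1^2\varepsilon(h))^{8/5}$. Since $82^{5/16}<4$,
\begin{equation}\label{eq:firstzero}
s_1^{-1}\le4\sqrt{\varepsilon(h)}.
\end{equation}

It remains to pass from $he_1$ to the vector-valued function $f$. Let
\[
K(s)=\frac{\partial^k}{\partial t^k}\log Z(she_1+tf)\Big|_{t=0}.
\]
This function is holomorphic in $\{|s|<s_1\}$, and $K(0)=\kappa_k$. Suppose $\Re s>0$. Since $|f_x|\le h_x$, we have $she_1+tf\in\Omega^\Lambda$ for all complex $t$ with $|t|<\Re s$. Write $f=a-ib$, where $a_x=(f_{x,1},0)$ and $b_x=(0,if_{x,\perp})$. The four directions $he_1\pm a$ and $he_1\pm b$ lie in $\mathcal C^\Lambda$. Let $A_\pm(t)$ and $B_\pm(t)$ be the derivatives of $\log Z$ in these directions at the point $she_1+tf$. They have nonnegative real part by Proposition~\ref{prop:LY}, and
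\[
\partial_t\log Z=\tfrac12(A_+-A_-)-\tfrac i2(B_+-B_-),\qquad A_+(0)+A_-(0)=B_+(0)+B_-(0)=2W'(s).
\]
Carath\'eodory's inequality states that a holomorphic function $A$ with $\Re A\ge0$ on $\{|t|<r\}$ satisfies $|A^{(j)}(0)|\le2\,j!\,r^{-j}\Re A(0)$ for $j\ge1$. Hence
\begin{equation}\label{eq:Kbound}
|K(s)|\le4\,(k-1)!\,|W'(s)|\,|\Re s|^{-(k-1)}.
\end{equation}
As $Z$ is even, \eqref{eq:Kbound} also holds for $\Re s<0$.

Let $r=s_1/2$. On the circle $|s|=r$ we have $|s^2+r^2|=2r|\Re s|$, and $|W'(s)|\le\frac43r\,(h,Gh)$ by Lemma~\ref{lem:LYcons}(i). The maximum principle for $(s^2+r^2)^{k-1}K(s)$ now gives
\[
|\kappa_k|\le\tfrac{32}3\,(k-1)!\,(4/s_1)^{k-2}\,(h,Gh).
\]
Together with \eqref{eq:firstzero}, this proves \eqref{eq:cumulant}. If $\varepsilon(h)\le2^{-9}$, then the cumulant series has radius of convergence larger than $1$. The odd cumulants vanish, and summing $|\kappa_k|/k!$ over even $k\ge4$ gives \eqref{eq:mgf}. \qed

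\section{Scaling limits}\label{sec:limits}

In this section $\Lambda=\Lambda_L$. We use the Fourier conventions and the infrared bound \eqref{eq:IR} of Appendix~\ref{sec:fourier}.

\subsection{Proof of Theorem~\ref{thm:trivial}}

We first work on the torus with $L$ much larger than $R$, and we compute $\Sigma_R$ in $\P_{\rho,L}$. Fix a smooth compactly supported function $f^*\ge|f|$, and let $h_x=f^*(x/R)/\Sigma_R$. The function $\Sigma_Rh$ is bounded by a constant times the sum of the indicators of a bounded number of translates of $B_R$. Since $G$ is translation invariant, positive semidefinite and entrywise nonnegative,
\begin{equation}\label{eq:hGh}
\av{T_R(f)^2}_{\rho,L}\le(h,Gh)\le C,\qquad \Sigma_R^2\ge R^dG(0,0).
\end{equation}
By the H\"older and Young inequalities,
\begin{equation}\label{eq:epssplit}
\varepsilon(h)\le\|h\,Gh\|_{8/5}+4d\,\|Gh\|_{16/5}^2 .
\end{equation}

For the first term, $(Gh)_x^2\le G(0,0)(h,Gh)$ by the Cauchy--Schwarz inequality. Hence \eqref{eq:hGh} gives $\|h\,Gh\|_\infty\le CR^{-d/2}$ and $\|h\,Gh\|_1\le C$. By interpolation,
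\[
\|h\,Gh\|_{8/5}\le CR^{-3d/16}\le CR^{-\omega/2}.
\]

For the second term, let $\delta=R^{-1/2}$. Write $Gh=g_0+g_1+g_2$, where the three parts contain the modes $p=0$, $0<|p|\le\delta$ and $|p|>\delta$. The constant part satisfies
\[
\|g_0\|_{16/5}=\chi\,|\Lambda|^{-11/16}\,\|h\|_1 .
\]
For $g_1$ we use the Hausdorff--Young inequality, then H\"older's inequality with $\frac{11}{16}=\frac12+\frac3{16}$, and then \eqref{eq:IR} and \eqref{eq:riemann}:
\[
\|g_1\|_{16/5}^2\le(h,Gh)\Big(\frac1{|\Lambda|}\sum_{0<|p|\le\delta}\hat G(p)^{8/3}\Big)^{3/8}\le C\delta^{\frac38(d-\frac83\alpha)}=CR^{-\omega/2}.
\]
This is where \eqref{eq:dim} is needed. Finally, summation by parts gives $|\hat h(p)|\le C_NR^d(R|p|)^{-N}/\Sigma_R$ for every $N$. Using \eqref{eq:IR} and \eqref{eq:hGh},
\[
\|g_2\|_{16/5}^2\le\|g_2\|_2^2\le C\delta^{-\alpha}\,G(0,0)\max_{|p|>\delta}|\hat h(p)|^2\le C_NR^{d+1-N},
\]
which is at most $CR^{-\omega/2}$ for a suitable $N$. Altogether,
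\begin{equation}\label{eq:epsfinal}
\varepsilon(h)\le CR^{-\omega/2}+C\big(\chi\,|\Lambda|^{-11/16}R^d/\Sigma_R\big)^2 .
\end{equation}

Now fix $R$, and let $\P_{\rho_k,L_k}\to\mu$ as in Definition~\ref{def:state}. By \eqref{eq:IR} and \eqref{eq:riemann}, $G(0,0)\le\chi/|\Lambda|+C$ stays bounded. Lemma~\ref{lem:LYcons}(i), extended to $h\ge0$ by continuity, gives $\av{e^{s\varphi_x^{(i)}}}_{\rho_k,L_k}\le e^{s^2G(0,0)/2}$ for all real $s$. Hence all moments and exponential moments of finite linear combinations of spins converge to those of $\mu$. In particular $\Sigma_R$ converges to a positive limit. Since $\frac23<\frac{11}{16}$, the last term in \eqref{eq:epsfinal} tends to zero. Choose $R_0$ so that $CR_0^{-\omega/2}<2^{-9}$. The two bounds of the theorem follow by passing to the limit in \eqref{eq:hGh} and \eqref{eq:mgf}. Applying them to real multiples and linear combinations of test functions shows that all limits are Gaussian. \qed

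\subsection{Proof of Theorem~\ref{thm:torus} and Corollary~\ref{cor:plateau}}

The function $f_L/\sfb$ is bounded by the constant $h=\sup|f|/(|\Lambda|\sfb)$. For this choice of $h$,
\begin{equation}\label{eq:epstorus}
(h,Gh)=\sup|f|^2,\qquad \varepsilon(h)\le(1+4d\chi)\,|\Lambda|^{-3/8}\sup|f|^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
In case (i), $\varepsilon(h)\to0$ and the variance of $(f_L,\varphi)/\sfb$ is bounded. Applying \eqref{eq:mgf} to all real multiples of $f$ shows that $\Xi(f)$ is a centred Gaussian variable. Since $\Xi$ is linear, it is a Gaussian field.

In case (ii), \eqref{eq:IR} gives $\hat G(p)\le CL^\alpha$ for $p\ne0$, so
\[
\av{(f_L,\varphi-\Phi_L)^2}_{\rho,L}\big/\sfb^2\le C\sup|f|^2\,L^\alpha/\chi\to0 .
\]
The claim follows, with $Y$ the limit of $\Phi_L/\sfb$.

Finally, $|\Lambda|^{3/8}=L^{\alpha+\omega}$ with $\omega>0$, so every sequence has a subsequence satisfying (i) or (ii).
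\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:plateau}]
Take $f\equiv e_1$. Then $3U=-\kappa_4$, and \eqref{eq:cumulant} and \eqref{eq:epstorus} give $U\le C(1+\chi)|\Lambda|^{-3/8}$. If $U\ge u$ and $L$ is large, it follows that $\chi\ge c|\Lambda|^{3/8}$, that is, $\sfb^2\ge cL^{\omega-(d-\alpha)}$.

Let $\pi_r$ be the uniform probability measure on $B_r$. By \eqref{eq:IR}, \eqref{eq:riemann} and Plancherel's identity,
\[
|G_r(x)-\sfb^2|\le\frac1{|\Lambda|}\sum_{p\ne0}\hat G(p)|\hat\pi_r(p)|^2\le\frac C{|\Lambda|}\sum_{0<|p|\le1/r}|p|^{-\alpha}+Cr^\alpha\|\pi_r\|_2^2\le Cr^{-(d-\alpha)}.
\]
Dividing by $\sfb^2$ completes the proof.
\end{proof}

\section{Zeros of the partition function}\label{sec:zeros}

It remains to prove Proposition~\ref{prop:LY}. Lee--Yang theorems for isotropic ferromagnets are classical for $n\le3$ \cite{SF,DN,Dunlop79,LS}. We need the domain $\Omega$ for every $n$, so we give a complete argument. Following Lieb and Sokal \cite{LS}, we obtain $Z$ by applying a differential operator to a product of single-site transforms. We then follow an extreme zero under a heat flow, an idea familiar in one variable from the theory initiated by de Bruijn \cite{dB}.

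\subsection{Heat flow of polynomials}

Let $\nabla^2=\sum_{i=1}^n\partial^2/\partial z_i^2$.

\begin{lemma}\label{lem:heat}
If a polynomial $p$ on $\C^n$ has no zeros in $\Omega$, then neither does $e^{t\nabla^2}p$, for any $t\ge0$.
\end{lemma}

We use the following theorem of G\aa rding; see \cite[Section~12.4]{Hormander}.

\begin{lemma}\label{lem:garding}
Let $F$ be a polynomial on $\C^n$ whose top-degree homogeneous part $F_N$ satisfies $F_N(e_1)\ne0$. Let $\Gamma$ be the connected component of $e_1$ in $\{y\in\R^n:F_N(y)\ne0\}$. Suppose that $F(w)\ne0$ whenever $\Im w_1>\tau$ and $w_\perp$ is real. Then $F(w)\ne0$ whenever $\Im w\in\tau e_1+\Gamma$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:heat}]
In the variable $w=(iz_1,z_\perp)$, the domain $\Omega$ and the operator $\nabla^2$ become
\[
\mathcal T=\{w:\Im w_1>|\Im w_\perp|\},\qquad D=-\partial_1^2+\partial_2^2+\dots+\partial_n^2 .
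\]
Call a polynomial \emph{good} if it has no zeros with $\Im w_1>0$ and $w_\perp$ real. It is enough to show that $e^{tD}p$ is good whenever $p$ has no zeros in $\mathcal T$. Indeed, we may then apply this to the translates $p(\cdot+w^0)$ with $w^0\in\mathcal T$, and every point of $\mathcal T$ has the form $w^0+i\epsilon e_1$. Let $N$ be the degree of $p$. We may assume $N\ge2$, as otherwise $Dp=0$.

\medskip\noindent\emph{Step 1: approximation.}
The top-degree part $p_N(w)=\lim_{s\to\infty}s^{-N}p(sw)$ has no zeros in $\mathcal T$ by Hurwitz's theorem, and none in $-\mathcal T$ by homogeneity. We may thus normalise $p_N(e_1)=1$. For $\xi\in\R^{n-1}$, the roots of $p_N(\cdot,\xi)$ are then real and lie in $[-|\xi|,|\xi|]$. Following Nuij \cite{Nuij}, let
\[
q=\prod_{i=2}^n(1+\epsilon w_i\partial_1)^N\,p\big(w_1,(1-\epsilon')w_\perp\big),\qquad 0<\epsilon\ll\epsilon'\ll1 .
\]
Let $P$ be a nonconstant polynomial in one variable and let $a\ne0$ be real. If $P$ has no zeros in the upper half-plane, then $\Im(P'/P)<0$ there, so $P+aP'$ has no zeros there either. If $P$ has only real roots, then so does $P+aP'$. In that case each old root loses one unit of multiplicity, and the new roots are simple, because $P'/P$ has negative derivative on $\R$. It follows that $q$ is good and that, for real $\xi\ne0$, the roots of $q_N(\cdot,\xi)$ are real and simple. For $\epsilon$ small compared with $\epsilon'$, they lie in $[-\vartheta|\xi|,\vartheta|\xi|]$ for some $\vartheta<1$. Hence the cone $\Gamma$ of $q_N$ contains $\{y_1>\vartheta|y_\perp|\}$.

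All these polynomials are monic of degree $N$ in $w_1$. By continuity of roots, it suffices to show that $q_t=e^{tD}q$ is good for all $t\ge0$.

\medskip\noindent\emph{Step 2: a first contact.}
For $c\in\C$ and $\xi\in\R^{n-1}$, let $I_c(t,\xi)$ be the largest imaginary part of a root of $q_t(\cdot,\xi)+c$. This is continuous in $(c,t,\xi)$. Suppose for a contradiction that $I_0(t_0,\xi_0)>\delta(1+t_0)$ for some $t_0$, $\xi_0$ and $\delta>0$. The same then holds for small $c$. Since $q$ is good and monic, $|q(w_1,\xi)|\ge(\Im w_1)^N$ when $\Im w_1>0$. Thus $I_c(0,\xi)<\delta$ for all $\xi$ if $|c|<\delta^N$.

By Sard's theorem for the map $(t,w)\mapsto q_t(w)$ from $\R\times\C^n$ to $\C$, we can choose such a small $c$ for which $q_t+c$ and $\nabla q_t$ have no common zero for any real $t$.

The homogeneous parts of $q_t+c$ of degrees $N$ and $N-1$ do not depend on $(t,c)$, and the roots of $q_N(\cdot,\xi)$ are simple on the compact set $|\xi|=1$. After rescaling by $|\xi|$, we see that the roots of $q_t(\cdot,\xi)+c$ and of $q(\cdot,\xi)$ differ by $O(1/|\xi|)$ as $|\xi|\to\infty$, uniformly in $t\in[0,t_0]$. Hence $I_c(t,\xi)<\delta$ for large $|\xi|$.

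There is therefore a first time $t_1>0$ at which $\max_\xi I_c(t,\xi)=\delta(1+t)$. Let $F=q_{t_1}+c$ and $\tau=\delta(1+t_1)$, and let $w^*$ be a zero of $F$ with $\Im w^*=\tau e_1$. By Lemma~\ref{lem:garding},
\begin{equation}\label{eq:contact}
F\text{ has no zeros in } w^*+\R^n+i\Gamma .
\end{equation}

\medskip\noindent\emph{Step 3: the velocity of the zero.}
The linear form $v\mapsto\nabla F(w^*)\cdot v=\lim_{s\downarrow0}F(w^*+sv)/s$ is not identically zero, by the choice of $c$. By \eqref{eq:contact} and Hurwitz's theorem it has no zeros in $\R^n+i\Gamma$. Hence $\lambda=\partial_1F(w^*)\ne0$, and we write $\nabla F(w^*)=\lambda\,(1,a)$. The vector $a$ is real, since otherwise the form would map $\R^n$ onto $\C$ and would vanish somewhere in $\R^n+ie_1$. Since the form does not vanish on $i\Gamma$, we also have $|a|\le\vartheta<1$.

Let $b_1=(1,-a)/\sqrt{1-|a|^2}\in\Gamma$, and complete it to a real basis $b_1,\dots,b_n$ which is orthonormal for the form $y_1^2-|y_\perp|^2$. Then, at $w^*$,
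\[
D=-\partial_{b_1}^2+\sum_{i\ge2}\partial_{b_i}^2,\qquad \partial_{b_1}F/\lambda>0,\qquad \partial_{b_i}F=0\quad(i\ge2).
\]
The polynomial $s\mapsto F(w^*+sb_1)$ has a simple zero at $0$. By \eqref{eq:contact}, its other zeros $r_j$ satisfy $\Im r_j\le0$. Since $\partial_{b_1}^2F/\partial_{b_1}F=-2\sum_j1/r_j$ at $w^*$, we get
\[
\Im\big(\partial_{b_1}^2F(w^*)/\lambda\big)\le0 .
\]
For $i\ge2$ and small real $s$, the equation $F(w^*+sb_i+re_1)=0$ has a solution $r=-\frac12s^2\,\partial_{b_i}^2F(w^*)/\lambda+O(s^3)$. By \eqref{eq:contact} we have $\Im r\le0$, and therefore
\[
\Im\big(\partial_{b_i}^2F(w^*)/\lambda\big)\ge0\qquad(i\ge2).
\]
Adding these inequalities gives $\Im(DF(w^*)/\lambda)\ge0$.

Let $w_1(t)$ be the simple root of $q_t(\cdot,w^*_\perp)+c$ which equals $w_1^*$ at $t=t_1$. Its velocity at $t_1$ is $-DF(w^*)/\lambda$, so $\Im w_1'(t_1)\le0$. On the other hand, $\Im w_1(t)<\delta(1+t)$ for $t<t_1$, with equality at $t_1$. This forces $\Im w_1'(t_1)\ge\delta$, a contradiction.
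\end{proof}

\subsection{Single-site measures}

Note first that $z\cdot z\notin(-\infty,0]$ for $z\in\Omega$. To see this, write $w=x+iy\in\mathcal T$ and $\mathsf q(x,y)=x_1y_1-x_\perp\cdot y_\perp$, so that $z\cdot z=-\mathsf q(w,w)$ and $\mathsf q(y,y)>0$. If $z\cdot z$ is real, then $\mathsf q(x,y)=0$, hence $\mathsf q(x,x)\le0$, and $z\cdot z=\mathsf q(y,y)-\mathsf q(x,x)>0$.

The next lemma is known (compare \cite{DN,LS}), but it is quick to derive here.

\begin{lemma}\label{lem:single}
For an admissible $\rho$ normalised to have mass one, $\hat\rho(z)=\int e^{z\cdot\varphi}\rho(\rd\varphi)$ has the form $\prod_j(1+z\cdot z/a_j)$ with $a_j>0$.
\end{lemma}

\begin{proof}
By rotation invariance, $\hat\rho$ is an entire function of $z\cdot z$, of order at most $2/3$. By Hadamard's theorem, it suffices to show that the zeros of this function are negative. For a sphere, this is the fact that the Bessel function $J_{n/2-1}$ has only real zeros.

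The density \eqref{eq:quartic} is the decreasing limit, as $N\to\infty$, of $p_N(\varphi)e^{-b_N|\varphi|^2/2}$, where
\[
p_N(z)=\big(1+\sqrt{g/(2N)}\;z\cdot z\big)^N,\qquad b_N=\sqrt{2gN}+\nu .
\]
For $b_N>0$, the Laplace transform of this function is a multiple of $e^{z\cdot z/(2b_N)}(e^{\nabla^2/(2b_N)}p_N)(z/b_N)$. It has no zeros in $\Omega$, by Lemma~\ref{lem:heat}. By dominated convergence and Hurwitz's theorem, the same holds for $\hat\rho$. In particular $\hat\rho(se_1)\ne0$ for $\Re s>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:LY}]
Use $2\varphi_x\cdot\varphi_y=|\varphi_x+\varphi_y|^2-|\varphi_x|^2-|\varphi_y|^2$ in \eqref{eq:ferro}, and absorb the last two terms into the single-site measures. The resulting measures $\rho_x$ are again admissible, up to normalisation. Let $X_{xy}=X_{yx}$ be independent standard Gaussian vectors in $\R^n$, one for each unordered pair. Then $Z(z)$ is a positive multiple of
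\begin{equation}\label{eq:HS}
\E\prod_x\hat\rho_x\Big(z_x+\sum_y\sqrt{J_{xy}}\,X_{xy}\Big).
\end{equation}

Replace each $\hat\rho_x$ by a finite partial product from Lemma~\ref{lem:single}. Their product over $x$ is a polynomial without zeros in $\Omega^\Lambda$. Averaging over one $X_{xy}$ preserves this property. Indeed, let $P$ be any such polynomial and let $z\in\Omega^\Lambda$. For small $\epsilon>0$, the polynomial
\[
p(v)=P\big(z+(v-\epsilon e_1)(\delta_x+\delta_y)\big)
\]
has no zeros in $\Omega$, because $\Omega$ is open and $\Omega+\Omega\subset\Omega$. The average of $P$ over $X_{xy}$ at $z$ equals $(e^{J_{xy}\nabla^2/2}p)(\epsilon e_1)$, which is nonzero by Lemma~\ref{lem:heat}.

Thus the truncated version $P$ of \eqref{eq:HS} has no zeros in $\Omega^\Lambda$. For $z\in\Omega^\Lambda$, $a\in\mathcal C^\Lambda$ and $\Re t\ge0$, we have $z+ta\in\Omega^\Lambda$. All zeros of $t\mapsto P(z+ta)$ therefore have negative real part, and so $\Re\partial_a\log P(z)\ge0$.

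The partial products are bounded in modulus by $\hat\rho_x(|z|e_1)\le\exp(C(1+|z|^{4/3}))$. By dominated convergence, the truncated versions converge to \eqref{eq:HS} locally uniformly. Both claims pass to the limit, the first by Hurwitz's theorem.
\end{proof}

\appendix
\section{Fourier transformation and the infrared bound}\label{sec:fourier}

For $p\in\frac{2\pi}L\Z^d\cap(-\pi,\pi]^d$, let $\hat h(p)=\sum_{x\in\Lambda_L}e^{-ip\cdot x}h_x$, and let $\hat G$ be the transform of $G(0,\cdot)$. Then $\hat G\ge0$, $\hat G(0)=\chi$ and $|\Lambda_L|^{-1}\sum_p\hat G(p)=G(0,0)$. For $0\le s<d$ and $\delta>0$,
\begin{equation}\label{eq:riemann}
\frac1{|\Lambda_L|}\sum_{0<|p|\le\delta}|p|^{-s}\le C_{d,s}\,\delta^{d-s}.
\end{equation}
The operator $(-\Delta)^{\alpha/2}$ has symbol $\lambda(p)^{\alpha/2}$, where $\lambda(p)=2\sum_{i=1}^d(1-\cos p_i)$.

For $x\ne y$, let $J_{xy}=-(-\Delta)^{\alpha/2}(x,y)$. For $\alpha=2$ this is the adjacency matrix. For $\alpha<2$,
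\begin{equation}\label{eq:Jlong}
J_{xy}=\frac{\sin(\pi\alpha/2)}\pi\int_0^\infty(a-\Delta)^{-1}(x,y)\,a^{\alpha/2}\,\rd a\ge0 .
\end{equation}
In both cases $\sum_yJ_{xy}=(-\Delta)^{\alpha/2}(x,x)\le4d$. The diagonal part can be absorbed into $\rho$ without affecting admissibility, so $\P_{\rho,L}$ has the form \eqref{eq:ferro}.

The nearest-neighbour interaction is reflection positive for the planes between sites. So is \eqref{eq:Jlong}, being a positive combination of covariances of massive free fields. For a reflection positive interaction, the infrared bound \cite{FSS,FILS} states that $\hat G(p)$ is at most the inverse of the symbol for $p\ne0$, whatever the single-site measure and the number of components. Thus
\begin{equation}\label{eq:IR}
\hat G(p)\le\lambda(p)^{-\alpha/2}\le C|p|^{-\alpha}\qquad(p\ne0).
\end{equation}

\end{document}
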